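\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[left=2.9cm,right=2.9cm,top=3cm,bottom=3cm]{geometry}

\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cN}{\mathcal{N}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{center}
\large{\textbf{\uppercase{The damped focusing energy-supercritical wave equation on a bounded domain}}}
\end{center}
\begin{center}
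Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{\baselineskip}

\noindent
\textbf{Abstract.} We describe the long-time behaviour of the focusing wave (or Klein-Gordon) equation with a positive damping on a compact manifold, for every energy-supercritical power $p$, with no assumption of symmetry, of smallness, or on a critical norm. In dimension $3$, for all $p > 5$, a solution either blows up in finite time or approaches the set of stationary solutions, strongly in the energy norm averaged over unit time intervals. Global solutions behave in the same way in any dimension, unless $q = 2(p+1)/(p-1)$ is an integer. In that case, the only possible loss of compactness is a concentration on a rectifiable set of codimension $q$, which satisfies a balance law of minimal surface type. Although the potential well has depth zero, we also prove that global solutions below a positive energy threshold are exponentially stabilised. The proofs replace $\epsilon$-regularity, which is not available for waves, by a martingale estimate for the stress-energy tensor.

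\section*{Introduction}

Throughout, $\overline{\Omega}$ is a smooth compact connected Riemannian manifold of dimension $N \geq 3$, with metric $g$, interior $\Omega$, and possibly empty boundary $\partial \Omega$. We fix $\beta \in \R$ such that
\[\Vert u \Vert_{H_0^1}^2 = \int_\Omega \left( \vert \nabla u \vert^2 + \beta u^2 \right) \mathrm{d}x\]
is the square of a norm equivalent to the usual norm of $H_0^1(\Omega)$. We also fix a damping $\gamma \in L^\infty(\Omega)$ with $\gamma \geq \alpha > 0$, and an energy-supercritical exponent $p > \frac{N+2}{N-2}$. We study the real-valued solutions of
\begin{equation}\label{KG}\tag{$\ast$}
\left\{
\begin{array}{rcccl}
\square u + \gamma \partial_t u + \beta u & = & \vert u \vert^{p-1} u & \quad & \text{in } \R_+ \times \Omega, \\
u & = & 0 & \quad & \text{on } \R_+ \times \partial \Omega,
\end{array}
\right.
\end{equation}
where $\square = \partial_t^2 - \Delta$. The static energy and the energy are
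\[J(w) = \frac{1}{2} \Vert w \Vert_{H_0^1}^2 - \frac{1}{p+1} \Vert w \Vert_{L^{p+1}}^{p+1} \quad \text{ and } \quad E(t) = J(u(t)) + \frac{1}{2} \Vert \partial_t u(t) \Vert_{L^2}^2,\]
and they obey the energy equality
\begin{equation}\label{eq_energy}
E(t_1) - E(t_2) = \int_{t_1}^{t_2} \int_\Omega \gamma \vert \partial_t u \vert^2 \dd x \dd t.
\end{equation}
We measure functions of $(t,x)$ with the quantity
\[\cN(v; a, b) = \int_a^b \left( \Vert v(t) \Vert_{H_0^1}^2 + \Vert \partial_t v(t) \Vert_{L^2}^2 + \Vert v(t) \Vert_{L^{p+1}}^{p+1} \right) \mathrm{d}t.\]
By a \emph{solution}, we mean a weak solution for which $\cN$ is finite on bounded intervals and which satisfies the local balance laws of energy and momentum (Definition \ref{def_solution}). This includes all classical solutions. A solution is \emph{global} if it is defined on $\R_+$. We write $\mathscr{S}$ for the set of stationary, that is time-independent, solutions. They need not be bounded. Finally, set
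\[q = \frac{2(p+1)}{p-1} \in (2, N), \quad \text{ so that } \quad \frac{1}{q} = \frac{1}{2} - \frac{1}{p+1}.\]
This number is an integer for only $N - 3$ supercritical values of $p$, and for none if $N = 3$.

A solution of a damped focusing wave equation is expected either to blow up or to settle down to equilibrium. For $N = p = 3$, and for a damping which is only assumed to satisfy the geometric control condition, Perrin \cite{Perrin, PerrinUniform} proved that a global solution approaches the set of stationary solutions, and that it decays exponentially if its energy is below that of the ground state. His work builds on the potential well of Payne and Sattinger \cite{PayneSattinger}, on the bounds of Cazenave \cite{Cazenave}, and on the stabilisation theorem of Joly and Laurent \cite{JolyLaurent}. For a constant damping, Haraux and Jendoubi \cite{HarauxJendoubi} proved that precompact trajectories converge when the nonlinearity is analytic. In the radial case on $\R^N$, Burq, Raugel and Schlag \cite{BRS} obtained the dichotomy for all subcritical powers when $N \leq 6$, and Gu and Zhao \cite{GuZhao} proved a soliton resolution for the critical power.

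All these arguments use that $H_0^1(\Omega)$ embeds in $L^{p+1}(\Omega)$ and that the Cauchy problem is well-posed in the energy space. Neither tool is available here. To our knowledge, the existing results on large global solutions of focusing supercritical wave equations either assume a bound on a critical norm, as in \cite{DKM}, or construct particular solutions, as in \cite{KriegerSchlag}. Our first result shows that the expected behaviour nevertheless holds.

\begin{thm}\label{thm_convergence}
Assume that $q \notin \N$, and let $u$ be a global solution of \textnormal{(\ref{KG})}. Then $E(t)$ decreases to a limit $E_\infty \geq 0$, and the following holds.
\begin{enumerate}
\item Every sequence $T_k \rightarrow + \infty$ has a subsequence along which, for some $w \in \mathscr{S}$ with $J(w) = E_\infty$,
\begin{equation}\label{eq_convergence}
\Vert u(T_k) - w \Vert_{L^2} + \cN\left( u - w; T_k - T, T_k + T \right) \longrightarrow 0 \quad \text{ for all } T > 0.
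\end{equation}
\item There is only one such limit $w$, so that \textnormal{(\ref{eq_convergence})} holds along every sequence, in each of the following cases:
\begin{enumerate}
\item $\mathscr{S} \cap \{ J = E_\infty \}$ is at most countable;
\item one of the limits is bounded, and $p$ is an odd integer;
\item one of the limits $w$ is bounded, and $- \Delta + \beta - p \vert w \vert^{p-1}$ is injective on $H_0^1(\Omega)$.
\end{enumerate}
\end{enumerate}
\end{thm}

In dimension $3$, the Cauchy problem is locally well-posed in $\left( H^2 \cap H_0^1 \right) \times H_0^1$, and we obtain a dichotomy for all supercritical powers.

\begin{cor}\label{cor_dichotomy}
Let $N = 3$, $p > 5$, and $\left( u^0, u^1 \right) \in \left( H^2(\Omega) \cap H_0^1(\Omega) \right) \times H_0^1(\Omega)$. Either the solution of \textnormal{(\ref{KG})} with these initial data blows up in $L^\infty(\Omega)$ in finite time, or it is global and satisfies the conclusions of Theorem \ref{thm_convergence}.
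\end{cor}

Our second result covers the remaining exponents, among which is the cubic nonlinearity in dimension $N \geq 5$. We write $\mathcal{H}^m$ for the Hausdorff measure, and $\diver_\Sigma$ for the tangential divergence along a rectifiable set $\Sigma$.

\begin{thm}\label{thm_integer}
Assume that $q \in \N$, and let $u$ be a global solution of \textnormal{(\ref{KG})}. Then $E(t)$ decreases to a limit $E_\infty \geq 0$. Every sequence $T_k \rightarrow + \infty$ has a subsequence for which there exist a weak solution $w \in H_0^1 \cap L^{p+1}$ of $- \Delta w + \beta w = \vert w \vert^{p-1} w$, a countably $(N-q)$-rectifiable set $\Sigma \subset \overline{\Omega}$, and a finite nonnegative measure $\nu = \vartheta\, \mathcal{H}^{N-q} \llcorner \Sigma$ with the following properties. The functions $u_k = u(T_k + \cdot)$ satisfy $u_k(0) \rightarrow w$ in $L^2(\Omega)$, $\partial_t u_k \rightarrow 0$ in $L^2_\mathrm{loc}(\R \times \overline{\Omega})$, and
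\[\vert \nabla u_k \vert^2 \dd x \dd t \rightharpoonup \left( \vert \nabla w \vert^2 \dd x + \nu \right) \mathrm{d}t, \qquad \vert u_k \vert^{p+1} \dd x \dd t \rightharpoonup \left( \vert w \vert^{p+1} \dd x + \nu \right) \mathrm{d}t.\]
One has $E_\infty = J(w) + \frac{1}{q} \nu(\overline{\Omega})$, and for every smooth vector field $Y$ with compact support in $\Omega$,
\begin{equation}\label{eq_balance}
\frac{1}{q} \int \diver_\Sigma Y \dd \nu = \int_\Omega \left( g\left( \nabla_{\nabla w} Y, \nabla w \right) - \left( \frac{\vert \nabla w \vert^2 + \beta w^2}{2} - \frac{\vert w \vert^{p+1}}{p+1} \right) \diver Y \right) \mathrm{d}x.
\end{equation}
In particular, if $w$ is bounded, then $\nu$ is a stationary varifold in $\Omega$.
\end{thm}

We turn to stabilisation. The depth of the Payne-Sattinger well is zero, and there are smooth data of arbitrarily small norm in $\left( H_0^1 \cap L^{p+1} \right) \times L^2$ and of negative energy, which cannot lead to a global solution. There is still a positive threshold below which blow-up is the only alternative to decay. Set
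\[d = \inf \left\{ J(w), \ w \in \mathscr{S}, \ w \neq 0 \right\},\]
with $d = + \infty$ if $\mathscr{S} = \{ 0 \}$.

\begin{thm}\label{thm_stabilisation}
One has $d > 0$. Let $E_0 \in (0, d)$, and if $q \in \N$, assume also that $E_0$ is sufficiently small. Then there exist $C, \lambda > 0$ such that every global solution of \textnormal{(\ref{KG})} with $E(0) \leq E_0$ satisfies
\[E(t) + \cN(u; t, t+1) \leq C e^{- \lambda t} E(0), \quad t \geq 1.\]
\end{thm}

\begin{rem}
By Theorem \ref{thm_convergence}, if $q \notin \N$, the distance from $(u(t), \partial_t u(t))$ to $\mathscr{S} \times \{ 0 \}$ in $\left( H_0^1 \cap L^{p+1} \right) \times L^2$ tends to zero outside a set of times whose measure in $[t, t+1]$ tends to zero. We do not prove that this exceptional set can be removed. We also do not treat a localised damping: unlike \cite{Perrin}, we need $\gamma \geq \alpha$ everywhere, to make the kinetic energy small everywhere.
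\end{rem}

\begin{rem}
Theorems \ref{thm_convergence} and \ref{thm_integer} come from a statement on sequences of solutions (Proposition \ref{prop_sequence}), in which the distinction between the two cases cannot be avoided. Indeed, let $q \in \N$, $\Omega = \mathbb{S}^q \times \mathbb{T}^{N-q}$ and $\beta = q(q-2)/4$. The conformal images of the constant solution on $\mathbb{S}^q$ are stationary solutions of constant energy which concentrate on a torus of codimension $q$.
\end{rem}

For sequences of stationary solutions, the role of the integrality of $q$ was found by Wang and Wei \cite{WangWei}, who adapted the analysis of harmonic maps by Lin \cite{Lin}. Their proof, like the theory of the supercritical heat equation \cite{CDZ}, rests on a monotonicity formula and on an $\epsilon$-regularity theorem of the kind proved by Pacard \cite{Pacard}. No such theorem is known for (\ref{KG}), which has no smoothing effect. The damping only makes $\partial_t u$ small in $L^2$, and this is a supercritical piece of information.

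Our substitute is Proposition \ref{prop_key}, which states that the potential energy is uniformly integrable, up to an error of the size of the kinetic energy. We follow the energy around a point through the dyadic scales, and look at the scales where a suitable density ratio breaks its previous record. A martingale inequality shows that, at all scales but a few, the stress-energy tensor is nearly a constant matrix times the energy. Since this tensor is divergence-free, the energy is then nearly invariant along the range of the matrix. The virial identity bounds the dimension of the kernel by $q$, and this is incompatible with a record when $q \notin \N$. When $q \in \N$, one flat configuration remains, and we exclude it at small density.

The link between the rank of a divergence-free measure and its dimension is due to Ambrosio and Soner \cite{AmbrosioSoner}, and was developed in \cite{DPR, ADHR}. Martingale models for such dimension bounds appear in \cite{ASW}. We also borrow the constancy argument of Allard \cite{Allard}, the pointwise interpolation of Hedberg \cite{Hedberg}, and the convergence method of Simon \cite{Simon}.

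\paragraph{Outline of the article.} Section 1 contains the definition of solutions, their averaged bounds, and the form of the equation in a chart. Section 2 is devoted to Proposition \ref{prop_key}. In Section 3, we identify the limits along time sequences, which gives the first part of Theorem \ref{thm_convergence} and Theorem \ref{thm_integer}. In Section 4, we prove a \L{}ojasiewicz inequality along solutions, and we deduce the second part of Theorem \ref{thm_convergence} and Theorem \ref{thm_stabilisation}.

\vspace{\baselineskip}
\noindent
\textit{Keywords:} damped wave equation, energy-supercritical nonlinearity, convergence to equilibrium, exponential stabilisation, defect measure, varifold.
\newline
\textit{MSC2020:} 35B40, 35B44, 35L71, 49Q15, 93D20.

\section{Preliminaries}

We write $f(y) = \vert y \vert^{p-1} y$ and $e = e(u) = \vert \partial_t u \vert^2 + \vert \nabla u \vert^2 + \vert u \vert^{p+1}$. For the covering and differentiation theorems of Besicovitch and for rectifiable sets, we refer to \cite{Mattila}.

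\subsection{Solutions and balance laws}

Equip $\R \times \overline{\Omega}$ with the Lorentzian metric $\langle \cdot, \cdot \rangle = - \mathrm{d}t^2 + g$, write $D$ for its gradient and its connection, and set
\[\mathcal{L}(u) = \frac{1}{2} \langle Du, Du \rangle + \frac{\beta}{2} u^2 - \frac{1}{p+1} \vert u \vert^{p+1}.\]

\begin{defn}\label{def_solution}
A \emph{solution} of (\ref{KG}) on an interval $I$ is a function $u$ such that $u(t) \in H_0^1(\Omega)$ for almost every $t$, $\cN(u; a, b) < \infty$ whenever $[a, b] \subset I$, the equation holds in the sense of distributions, and
\begin{equation}\label{eq_stress}
\int_I \int_\Omega \left( \langle D_{Du} X, Du \rangle - \mathcal{L}(u) \diver X + \gamma \partial_t u \, Xu \right) \mathrm{d}x \dd t = 0
\end{equation}
for every smooth vector field $X$ on $I \times \overline{\Omega}$ which is tangent to $I \times \partial \Omega$ and is supported over a compact subset of the interior of $I$.
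\end{defn}

By density, the equation can be tested against any function of $H^1 \cap L^{p+1}$ which vanishes on the boundary and has compact support in time. With $X = \chi(t) \partial_t$, identity (\ref{eq_stress}) shows that $E$ agrees almost everywhere with a continuous function satisfying (\ref{eq_energy}). We always use this representative.

If a weak solution belongs to $H^2 \cap L^{2p}$ locally in time, then $Xu$ is an allowed test function, and (\ref{eq_stress}) follows from an integration by parts. In particular, bounded time-independent weak solutions belong to $\mathscr{S}$.

If $N = 3$, then $f$ is Lipschitz continuous from the bounded sets of $H^2 \cap H_0^1$ to $H_0^1$, and $\Vert f(u) \Vert_{H_0^1} \lesssim \Vert u \Vert_{L^\infty}^{p-1} \Vert u \Vert_{H_0^1}$. The fixed point theorem in the domain $\left( H^2 \cap H_0^1 \right) \times H_0^1$ of the linear generator gives a unique maximal solution, which can be continued as long as it is bounded in $L^\infty$. It is a solution in the sense above, so Corollary \ref{cor_dichotomy} follows from Theorem \ref{thm_convergence}.

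\subsection{Averaged bounds on global solutions}

The next lemma is a form of the classical virial argument (see \cite{PayneSattinger, Cazenave}).

\begin{lem}\label{lem_averaged}
There exists $C > 0$ such that every global solution satisfies, for $t \geq 0$,
\[E(t) \geq 0, \qquad \int_t^\infty \Vert \partial_t u \Vert_{L^2}^2 \leq \frac{E(t)}{\alpha}, \qquad \cN(u; t+1, t+2) \leq C E(t).\]
\end{lem}

\begin{proof}
Let $\mathsf{n}(t)$ be the integrand in the definition of $\cN(u; \cdot, \cdot)$, and set $V = \int_\Omega \left( u \partial_t u + \frac{\gamma}{2} u^2 \right) \mathrm{d}x$. Testing the equation against $\chi(t) u$, we see that $V$ is locally absolutely continuous and that
\begin{equation}\label{eq_virial}
V^\prime + \frac{p+3}{2} E = \frac{p+7}{4} \Vert \partial_t u \Vert_{L^2}^2 + \frac{p-1}{4} \Vert u \Vert_{H_0^1}^2 + \frac{1}{q} \Vert u \Vert_{L^{p+1}}^{p+1} \geq c\, \mathsf{n}.
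\end{equation}
H\"older's inequality gives $\vert V \vert \lesssim (1 + \mathsf{n})^{b}$ with $b = \frac{1}{2} + \frac{1}{p+1} < 1$. If $E(t_0) < 0$, then $V^\prime \gtrsim 1 + \mathsf{n} \gtrsim 1 + \vert V \vert^{1/b}$ on $[t_0, + \infty)$, which is impossible. This proves the first estimate, and the second follows from (\ref{eq_energy}).

Now multiply (\ref{eq_virial}) by $\chi^2$, where $\chi$ is a cut-off supported in $(t, t+3)$ and equal to $1$ on $[t+1, t+2]$. One finds
\[c \int \chi^2 \mathsf{n} \leq C E(t) + C \int \chi \Vert u \Vert_{L^2} \Vert \partial_t u \Vert_{L^2} \leq C E(t) + \frac{c}{2} \int \chi^2 \mathsf{n} + C \int_t^{t+3} \Vert \partial_t u \Vert_{L^2}^2,\]
which gives the third estimate.
\end{proof}

\subsection{The equation in a chart}

Set $n = N + 1$. We write $z = (t, x) \in \R^n$, $\partial$ for the Euclidean gradient in $z$, $B(z, r)$ for Euclidean balls, and $B_r = B(0, r)$. In a chart, $e = \vert \partial u \vert^2 + \vert u \vert^{p+1}$. The divergence of a matrix is taken column by column.

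\begin{defn}\label{def_local}
Fix $C_0 \geq 1$. Let $g = g(x)$ be a $C_0$-Lipschitz metric with $C_0^{-1} \leq g \leq C_0$, and set $\rho = \sqrt{\det g}$ and $G = \rho \operatorname{diag}(-1, g^{-1})$. A \emph{local solution} is a function $u \in H^1(B_2) \cap L^{p+1}(B_2)$ such that, for some such metric, the tensor
\[T = G \left( \partial u \otimes \partial u \right) - \left( \frac{1}{2} G \partial u \cdot \partial u - \frac{\rho}{p+1} \vert u \vert^{p+1} \right) \mathrm{Id}\]
and the function $u$ satisfy
\begin{equation}\label{eq_local}
- \diver (G \partial u) = \rho f(u) + \mathsf{R}, \qquad \diver T = \mathsf{R}^\prime,
\end{equation}
where $\mathsf{R}$ and $\mathsf{R}^\prime$ are functions with $\vert \mathsf{R} \vert \leq C_0 (\vert \partial u \vert + \vert u \vert)$ and $\vert \mathsf{R}^\prime \vert \leq C_0 (e + u^2)$.
\end{defn}

If $u$ is a local solution, $r \leq 1$ and $B(z_0, 2r) \subset B_2$, then $u_r(z) = r^{2/(p-1)} u(z_0 + rz)$ is a local solution with the same constant $C_0$, and
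\begin{equation}\label{eq_scaling}
\int_{B_2} e(u_r) = r^{q-n} \int_{B(z_0, 2r)} e(u).
\end{equation}

In an interior chart, a solution of (\ref{KG}) satisfies (\ref{eq_local}), the terms which contain $\beta$, $\gamma$ or a Christoffel symbol being put in the remainders. Near a boundary point, we use boundary normal coordinates, and we extend $u$ oddly and $g$, $\gamma$ evenly under the reflection $\iota : x_N \mapsto - x_N$. The extended metric is Lipschitz continuous. Testing the extension against a function $\phi$, or a vector field $X$, amounts to testing $u$ against $\phi - \phi \circ \iota$, or $X + \iota_\ast X$. The former vanishes on the boundary and the latter is tangent to it, so (\ref{eq_local}) holds across the boundary. After a dilation, each of these charts contains $B_2$. Thus $[-1, 1] \times \overline{\Omega}$ is covered by finitely many balls $B_1$ such that $B_2$ lies over the time interval $(-2, 2)$, and in which every solution is a local solution, with a fixed $C_0$.

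\section{Non-concentration of the potential energy}

Here, we prove the main estimate of the article.

\begin{prop}\label{prop_key}
Fix $C_0 \geq 1$ and $H \geq 0$. There exists $C_1 > 0$ with the following property. For every $\epsilon > 0$, there exist $A, h > 0$ such that every local solution with $\int_{B_2 \cap \{ e > H \}} e \leq A$ satisfies
\begin{equation}\label{eq_key}
\int_{B_1 \cap \{ \vert u \vert > h \}} \vert u \vert^{p+1} \leq \epsilon \int_{B_2 \cap \{ e > H \}} e + C_1 \int_{B_2} \vert \partial_t u \vert^2.
\end{equation}
If $q \notin \N$, then $A$ can be prescribed arbitrarily, with $h$ depending on $A$.
\end{prop}

Summing over the charts of Section 1.3, in which the two definitions of $e$ are comparable, one obtains the following.

\begin{cor}\label{cor_key}
Proposition \ref{prop_key} holds for solutions of \textnormal{(\ref{KG})} on $[-2, 2]$, with $(-1, 1) \times \Omega$ and $(-2, 2) \times \Omega$ in place of $B_1$ and $B_2$.
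\end{cor}

\subsection{Records and a square function}

Fix $\sigma$ with $\lceil q \rceil - 1 < \sigma < q$, and set $s = n - \sigma \in (0, n)$. Given a local solution, let $\mu$ be the measure on $\R^n$ with density $e \mathbf{1}_{B_2 \cap \{ e > H \}}$, and let $\omega$ be the square root of this density. For $z \in B_1$ and $j \geq 0$, set
\[r_j = 2^{-j} \quad \text{ and } \quad a_j(z) = r_j^{-s} \mu(B(z, r_j)).\]
Note that $a_{j+1} \leq 2^s a_j$. We say that $j$ is a \emph{record} for $z$ if $a_j(z) \geq 1$ and $a_j(z) \geq a_i(z)$ for all $i \leq j$. In that case,
\begin{equation}\label{eq_record}
\mu(B(z, R r_j)) \leq (2R)^s \mu(B(z, r_j)), \quad 1 \leq R \leq 2^j.
\end{equation}

We use the $2^n$ shifted dyadic systems
\[\left\{ 2^{-i} \left( [0, 1)^n + m + (-1)^i \mathbf{a} \right), \ i \geq 0, \ m \in \mathbb{Z}^n \right\}, \quad \mathbf{a} \in \left\{ 0, \tfrac{1}{3} \right\}^n.\]
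Each of them is nested, and every ball of radius $r \leq \frac{1}{12}$ lies in a cube of one of them, of side at most $12 r$. Below, a cube is always a cube of one of these systems. The function
\[P = e^{-1} \left( \partial u \otimes \partial u, \vert u \vert^{p+1} \right)\]
is defined $\mu$-almost everywhere, and $\vert P \vert \leq 1$. Write $P_Q$ for the average of $P$ on $Q$ with respect to $\mu$ (zero if $\mu(Q) = 0$), and $\omega_Q$ for the average of $\omega$ on $Q$ with respect to the Lebesgue measure. Set
\[\Delta(Q) = \sum_{Q^\prime \text{ child of } Q} \left( \mu(Q^\prime) \vert P_{Q^\prime} - P_Q \vert^2 + \vert Q^\prime \vert \, \vert \omega_{Q^\prime} - \omega_Q \vert^2 \right).\]
Martingale differences are orthogonal, in $L^2(\mu)$ for $P$ and in $L^2(\mathrm{d}z)$ for $\omega$. Hence
\begin{equation}\label{eq_bessel}
\sum_Q \Delta(Q) \leq 2^{n+1} \mu(B_2).
\end{equation}
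For an integer $\ell \geq 1$ and $j \geq \ell$, let $\mathcal{D}_\ell(z, j)$ be the sum of $\Delta(Q)$ over the cubes $Q \subset B(z, 2^\ell r_j)$ of side at least $2^{-\ell} r_j$.

\begin{lem}\label{lem_record}
There exists $\ell$, depending only on $N$, $p$, $\sigma$, $C_0$ and $H$, such that the following holds for every local solution. Let $j \geq \ell$ be a record for $z \in B_1$. If $q \in \N$, assume also that $r_j^{q-n} \mu(B(z, r_j)) \leq \frac{1}{\ell}$. Then
\[\int_{B(z, 2 r_j)} \vert \partial_t u \vert^2 \geq \frac{1}{\ell} \mu(B(z, 2 r_j)) \quad \text{ or } \quad \mathcal{D}_\ell(z, j) \geq \frac{1}{\ell} \mu(B(z, r_j)).\]
\end{lem}

\begin{proof}
Assume that for every $k$, the statement with $\ell = k$ fails for some $u_k$, $z_k$ and $j_k \geq k$. Set $\varrho_k = r_{j_k} \rightarrow 0$, $m_k = \mu_k(B(z_k, \varrho_k)) \geq \varrho_k^s$, and $\Theta_k = \varrho_k^{q-n} m_k$. If $q \in \N$, then $\Theta_k \rightarrow 0$. We rescale by setting
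\[v_k(\zeta) = \left( \frac{\varrho_k^{n-2}}{m_k} \right)^{\frac{1}{2}} u_k(z_k + \varrho_k \zeta), \quad y_k = \Theta_k^{1/q} v_k, \quad \tilde{e}_k = \vert \partial v_k \vert^2 + \vert y_k \vert^{p+1}, \quad \tilde{\mu}_k = \frac{\mu_k(z_k + \varrho_k \, \cdot)}{m_k}.\]
Then $\tilde{e}_k(\zeta) = \varrho_k^n m_k^{-1} e(u_k)(z_k + \varrho_k \zeta)$, so on every fixed ball, $\tilde{e}_k$ and the density of $\tilde{\mu}_k$ differ by at most $H \varrho_k^{n-s} \rightarrow 0$. By (\ref{eq_record}), after extraction, $\tilde{\mu}_k$ and $\tilde{e}_k \dd \zeta$ converge weakly to a measure $\tilde{\mu}$ on $\R^n$ with
\begin{equation}\label{eq_growth}
\tilde{\mu}(\overline{B_1}) \geq 1 \quad \text{ and } \quad \tilde{\mu}(B_R) \leq (2R)^s, \quad R \geq 1.
\end{equation}
We may assume that the rescaled coefficients $g_k$, $\rho_k$, $G_k$ converge locally uniformly to constants $g_\infty$, $\rho_\infty$, $G_\infty$. Since $u^2 \leq 1 + e$ and $\varrho_k^n \leq m_k$, equations (\ref{eq_local}) become
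\begin{equation}\label{eq_rescaled}
- \diver (G_k \partial v_k) = \rho_k \Theta_k^{1/q} f(y_k) + o_{L^2_\mathrm{loc}}(1), \qquad \diver \tilde{T}_k = o_{L^1_\mathrm{loc}}(1),
\end{equation}
where $\tilde{T}_k$ is defined like $T$, with $\partial v_k$ in place of $\partial u$ and $y_k$ in place of $u$. We reach a contradiction in four steps.

\paragraph{Step 1: the limit has a constant direction.} Fix $R \geq 2$ and $i \in \N$. For $k$ large, take a cube $Q_k \supset B(z_k, R \varrho_k)$ of side at most $12 R \varrho_k$. This cube and its descendants of the first $i$ generations are all counted in $\mathcal{D}_k(z_k, j_k) < m_k / k$. By orthogonality, the averages of $P$ and of $\omega$ on the descendants of generation $i$ differ from their averages on $Q_k$ by at most $(m_k / k)^{1/2}$, in $L^2(Q_k, \mu_k)$ and in $L^2(Q_k, \mathrm{d}z)$ respectively. A smooth test function of $\zeta$ supported in $B_R$ oscillates by $O(2^{-i})$ on each of these descendants. Let $k \rightarrow \infty$, along a subsequence, and then $i \rightarrow \infty$. We find that in $B_R$, the weak limit of $\left( \partial v_k \otimes \partial v_k, \vert y_k \vert^{p+1} \right) \mathrm{d}\zeta$ is a constant multiple of $\tilde{\mu}$, and the weak $L^2$ limit of $\tilde{e}_k^{1/2}$ is a constant $c$.

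These constants do not depend on $R$. Since $c^2 \vert B_R \vert \leq (2R)^s$ for all $R$ and $s < n$, one has $c = 0$. Thus there are a constant symmetric matrix $\tau \geq 0$ and a constant $\kappa \geq 0$, with $\tr \tau + \kappa = 1$, such that
\begin{equation}\label{eq_polar}
\partial v_k \otimes \partial v_k \dd \zeta \rightharpoonup \tau \tilde{\mu}, \qquad \vert y_k \vert^{p+1} \dd \zeta \rightharpoonup \kappa \tilde{\mu}, \qquad \tilde{e}_k^{1/2} \rightarrow 0 \text{ in } L^1_\mathrm{loc}.
\end{equation}
By assumption, $\int_{B_2} \vert \partial_t v_k \vert^2 \leq 4^s / k$. Hence the time-time entry of $\tau$ vanishes, and as $\tau \geq 0$, one has $\tau = \operatorname{diag}(0, \tau^\prime)$.

\paragraph{Step 2: the virial identity.} Let $\overline{v}_k$ and $\overline{y}_k$ be the averages of $v_k$ and $y_k$ on $B_R$. By (\ref{eq_polar}), one has $\overline{y}_k \rightarrow 0$, and $v_k - \overline{v}_k$ is bounded in $H^1(B_R)$ and tends to zero in $L^1(B_R)$. So it tends to zero in $L^2(B_R)$. Test the first equation of (\ref{eq_rescaled}) against $\phi (v_k - \overline{v}_k)$, with $\phi \in \mathscr{C}_\mathrm{c}^\infty(B_R)$. This gives
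\[\int \phi \, G_k \partial v_k \cdot \partial v_k = \int \phi \rho_k f(y_k) (y_k - \overline{y}_k) + o(1) = \int \phi \rho_k \vert y_k \vert^{p+1} + o(1).\]
Hence $\tr \left( g_\infty^{-1} \tau^\prime \right) = \kappa$. In particular $\kappa > 0$, because $\tr \tau^\prime + \kappa = 1$.

\paragraph{Step 3: translation invariance.} By Steps 1 and 2, $\tilde{T}_k \dd \zeta \rightharpoonup \rho_\infty T_\infty \tilde{\mu}$, with
\[T_\infty = \operatorname{diag}\left( 0, g_\infty^{-1} \tau^\prime \right) - \frac{\kappa}{q} \mathrm{Id}.\]
The matrix $g_\infty^{-1} \tau^\prime$ is diagonalisable, with nonnegative eigenvalues of sum $\kappa$. Therefore the dimension $m$ of the kernel of $T_\infty$ is at most $q$. By (\ref{eq_rescaled}), one has $\diver (T_\infty \tilde{\mu}) = 0$, which means that $\tilde{\mu}$ is invariant under translation by the range of $T_\infty$. The ball $B_R$ contains $\gtrsim R^{n-m}$ disjoint such translates of $\overline{B_1}$, for $R$ large. Comparing with (\ref{eq_growth}), one finds $n - m \leq s$, that is, $m \geq \sigma > \lceil q \rceil - 1$. Thus $m = q$. If $q \notin \N$, this is the desired contradiction.

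\paragraph{Step 4: the flat case.} We are left with the case $m = q \in \N$ and $\Theta_k \rightarrow 0$. After a linear change of the space variables, we may assume that $g_\infty = \mathrm{Id}$. Then $\tau$ is $\frac{\kappa}{q}$ times the orthogonal projection on a subspace $W$ of dimension $q$, and the range of $T_\infty$ is $V = W^\perp$, which contains the time axis. Write $\zeta = (\xi, \eta) \in V \times W$. One has $\partial_\xi v_k \rightarrow 0$ in $L^2_\mathrm{loc}$, and $\tilde{\mu} = \mathrm{d}\xi \otimes \mu^\prime$. Choose $\phi \in \mathscr{C}_\mathrm{c}^\infty(W)$ with $\phi \geq 0$ and $\int \phi \dd \mu^\prime > 0$, and set
\[\lambda_k(\xi) = \int_W \left( \frac{1}{2} \vert \partial v_k \vert^2 - \frac{1}{p+1} \vert y_k \vert^{p+1} \right) \phi(\eta) \dd \eta.\]
Then $\lambda_k$ is bounded in $L^1_\mathrm{loc}(V)$, and it converges weakly, in the sense of measures, to the constant $\lambda = \frac{\kappa}{q} \int \phi \dd \mu^\prime > 0$. Let $U$ be the unit ball of $V$.

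First, we show that $\lambda_k \rightarrow \lambda$ in measure on $U$. The columns of $\tilde{T}_k$ corresponding to $V$ are those of $- \left( \frac{1}{2} \vert \partial v_k \vert^2 - \frac{1}{p+1} \vert y_k \vert^{p+1} \right) \mathrm{Id}$, up to $o_{L^1_\mathrm{loc}}(1)$. Multiply their divergence by $\phi$ and integrate in $\eta$. If $\chi \in \mathscr{C}_\mathrm{c}^\infty(V)$ equals $1$ near $\overline{U}$, one obtains
\[\partial_i (\chi \lambda_k) = \lambda_k \partial_i \chi + \psi_k^i + \sum_l \partial_l \psi_k^{il},\]
where $\psi_k^i$ and $\psi_k^{il}$ are supported in $\supp \chi$ and tend to zero in $L^1(V)$. If $\mathcal{F}$ is the fundamental solution of the Laplacian of $V$, then
\[\chi \lambda_k = \sum_i \partial_i \mathcal{F} \ast (\lambda_k \partial_i \chi) + \sum_i \partial_i \mathcal{F} \ast \psi_k^i + \sum_{i, l} \partial_i \partial_l \mathcal{F} \ast \psi_k^{il}.\]
The first sum converges uniformly on $U$ to $\lambda$, since $\nabla \chi$ vanishes near $\overline{U}$. The second one tends to zero in $L^1(U)$. The third one is, by difference, a locally integrable function. It tends to zero in measure by the weak $(1,1)$ inequality of Calder\'on and Zygmund, applied to its mollifications. This proves the claim.

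Second, we show that $\lambda_k$ is small from above on half of $U$. Take a cut-off $\tilde{\chi} \in \mathscr{C}_\mathrm{c}^\infty(B_R, [0, 1])$ equal to $1$ near $\overline{U} \times \supp \phi$, and set $F_k = \tilde{\chi} \vert y_k \vert^p$. This sequence is bounded in $L^{(p+1)/p}$. The maximal inequality in $V$, applied to $\xi \mapsto \int_W F_k^{(p+1)/p} \dd \eta$, provides sets $U_k \subset U$ with $\vert U_k \vert \geq \frac{1}{2} \vert U \vert$ such that
\[\int_{B(\zeta, r)} F_k^{(p+1)/p} \leq C r^{n-q}, \quad \zeta \in U_k \times W, \quad r > 0.\]
For such $\zeta$, the average of $F_k$ on $B(\zeta, r)$ is at most $C r^{- 1 - q/2}$, by H\"older's inequality. Let $M$ be the Hardy-Littlewood maximal operator. Splitting the integral at the distance $r$ and optimising in $r$, one gets
\[\int \frac{F_k(\zeta^\prime)}{\vert \zeta - \zeta^\prime \vert^{n-1}} \dd \zeta^\prime \lesssim \inf_{r > 0} \left( r M F_k(\zeta) + r^{-q/2} \right) \lesssim M F_k(\zeta)^{\frac{p+1}{2p}},\]
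and the right-hand side is bounded in $L^2$. Now $(G_k - \mathrm{Id}) \partial v_k \rightarrow 0$ in $L^2_\mathrm{loc}$ and $v_k - \overline{v}_k \rightarrow 0$ in $L^2(B_R)$. So (\ref{eq_rescaled}) can be written
\[- \Delta_\zeta \left( \tilde{\chi} (v_k - \overline{v}_k) \right) = \diver \psi_k + \psi_k^\prime + O\left( \Theta_k^{1/q} F_k \right),\]
where $\psi_k$ and $\psi_k^\prime$ are supported in $B_R$ and tend to zero in $L^2$. Inverting the Laplacian of $\R^n$ and using $\Theta_k \rightarrow 0$, we conclude that $\partial v_k \rightarrow 0$ in $L^2(U_k \times \supp \phi)$. Hence $\int_{U_k} \max(\lambda_k, 0) \rightarrow 0$. As $\lambda_k \rightarrow \lambda > 0$ in measure, this is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop_key}}

Let $\ell$ be given by Lemma \ref{lem_record}, and assume that $\mu(B_2) \leq A$. Set $L = \max(1, 2^{\ell s} A)$, so that $a_j \leq L$ for $j \leq \ell$. For an integer $K \geq 1$ to be chosen, set
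\[Z = \left\{ z \in B_1, \ \sup_j a_j(z) > 2^{Ks} L \right\}.\]
If $q \in \N$, we choose $A$, depending on $K$, so small that $L = 1$ and $2^{Ks} A^{(q - \sigma)/s} \leq \frac{1}{\ell}$.

\paragraph{Step 1: the set $Z$ carries little energy.} Let $z \in Z$. For $i = 0, \dots, K-1$, consider the first index $j$ such that $a_j(z) > 2^{is} L$. It is a record, it is larger than $\ell$, and $a_j(z) \leq 2^{(i+1)s} L$. In particular, these $K$ records are distinct. If $q \in \N$, each of them satisfies $r_j^s \leq \mu(B(z, r_j)) \leq A$, so that
\[r_j^{q-n} \mu(B(z, r_j)) = r_j^{q - \sigma} a_j(z) \leq A^{(q - \sigma)/s} 2^{Ks} \leq \frac{1}{\ell}.\]
Thus Lemma \ref{lem_record} applies to all of them. Let $Z_0$ be the set of $z \in B_1$ for which the first alternative of the lemma holds for some $j \geq \ell$. Let $Z_j$ be the set of $z \in B_1$ for which the second one holds at the index $j$. Then every point of $Z \setminus Z_0$ belongs to at least $K$ of the sets $Z_j$, $j \geq \ell$.

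By the Besicovitch covering theorem, $\mu(Z_0) \leq C \ell \int_{B_2} \vert \partial_t u \vert^2$. If $(z_i)$ is a maximal $r_j$-separated family in $Z_j$, then
\[\mu(Z_j) \leq \sum_i \mu(B(z_i, r_j)) \leq \ell \sum_i \mathcal{D}_\ell(z_i, j) \leq C_\ell \sum_Q \Delta(Q),\]
where the last sum is over the cubes of side between $2^{-\ell} r_j$ and $2^{\ell + 1} r_j$. Summing over $j$ and using (\ref{eq_bessel}), one finds
\begin{equation}\label{eq_Z}
\mu(Z) \leq C \ell \int_{B_2} \vert \partial_t u \vert^2 + \frac{C_\ell^\prime}{K} \mu(B_2).
\end{equation}
We set $C_1 = C \ell$, and we fix $K$ such that $C_\ell^\prime / K \leq \epsilon / 2$. If $h^{p+1} \geq H$, then the integral of $\vert u \vert^{p+1}$ on $Z \cap \{ \vert u \vert > h \}$ is at most $\mu(Z)$.

\paragraph{Step 2: a subcritical bound outside $Z$.} In this step, constants may depend on $K$, $L$ and $H$. For $z \in B_1 \setminus Z$, the average of $e$ on $B(z, r_j)$ is at most $C r_j^{- \sigma}$, for every $j \geq 0$. Let $\mathcal{M}(z)$ be $1$ plus the supremum in $j$ of these averages. At a Lebesgue point of $u$, the Poincar\'e inequality on the balls $B(z, r_i)$, $i \geq j$, gives
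\[\vert u(z) \vert \leq C r_j \mathcal{M}(z)^{\frac{1}{2}} + C r_j^{- \frac{\sigma}{p+1}}.\]
Fix $\sigma^\prime \in (\sigma, q)$, and choose $j$ such that $r_j$ is comparable to $\mathcal{M}(z)^{- 1 / \sigma^\prime}$. Since $\frac{1}{2} - \frac{1}{\sigma^\prime} < \frac{1}{p+1}$ and $\sigma < \sigma^\prime$, there exists $b \in (0, 1)$ such that
\[\vert u \vert^{p+1} \leq C \mathcal{M}^b \quad \text{ almost everywhere in } B_1 \setminus Z.\]
One has $\mathcal{M} \leq 1 + H + M\mu$, so the maximal inequality gives $\left\vert \{ \mathcal{M} > \Lambda \} \right\vert \leq C \Lambda^{-1} \mu(B_2)$ for $\Lambda \geq 2(1 + H)$. For $h$ large and $\Lambda = \left( h^{p+1} / C \right)^{1/b}$, we deduce
\[\int_{(B_1 \setminus Z) \cap \{ \vert u \vert > h \}} \vert u \vert^{p+1} \leq C \int_{\{ \mathcal{M} > \Lambda \}} \mathcal{M}^b \leq C \Lambda^{b-1} \mu(B_2) \leq \frac{\epsilon}{2} \mu(B_2).\]
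Together with (\ref{eq_Z}), this proves (\ref{eq_key}). \qed

\section{Convergence along a time sequence}

If $u$ is a global solution, then by Lemma \ref{lem_averaged}, the constant sequence $u_k = u$ satisfies the assumptions of the next proposition for any $T_k \rightarrow + \infty$. So this proposition implies the first part of Theorem \ref{thm_convergence}, and Theorem \ref{thm_integer}.

\begin{prop}\label{prop_sequence}
Let $u_k$ be global solutions whose energies $E_k$ satisfy $\sup_k E_k(0) < \infty$. Let $T_k \rightarrow + \infty$ be such that $E_k(T_k)$ has a limit $E_\infty$, and
\[\int_{T_k - T}^{T_k + T} \Vert \partial_t u_k \Vert_{L^2}^2 \dd t \longrightarrow 0 \quad \text{ for all } T > 0.\]
Then a subsequence of $u_k(T_k + \cdot)$ converges as in the first part of Theorem \ref{thm_convergence} if $q \notin \N$, and as in Theorem \ref{thm_integer} if $q \in \N$.
\end{prop}

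We translate in time, and write $u_k$ for $u_k(T_k + \cdot)$.

\subsection{Defect measures, and the case $q \notin \N$}

By Lemma \ref{lem_averaged}, the sequence $(u_k)$ is bounded in $H^1_\mathrm{loc} \cap L^{p+1}_\mathrm{loc}(\R \times \overline{\Omega})$. After extraction, it converges weakly in this space, strongly in $L^2_\mathrm{loc}$ and in $L^p_\mathrm{loc}$, and almost everywhere. As $\partial_t u_k \rightarrow 0$ in $L^2_\mathrm{loc}$, the limit is a function $w \in H_0^1 \cap L^{p+1}$ of $x$ only, and $u_k(0) \rightarrow w$ in $L^2(\Omega)$. The function $w$ is a weak solution of $- \Delta w + \beta w = f(w)$. We may assume that
\[\vert u_k \vert^{p+1} \dd x \dd t \rightharpoonup \vert w \vert^{p+1} \dd x \dd t + \hat{\nu}, \qquad \nabla u_k \otimes \nabla u_k \dd x \dd t \rightharpoonup \nabla w \otimes \nabla w \dd x \dd t + \hat{\tau},\]
where $\hat{\nu}$ is a nonnegative measure on $\R \times \overline{\Omega}$, and $\hat{\tau}$ is a measure with values in nonnegative symmetric tensors.

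For $\phi \in \mathscr{C}_\mathrm{c}^\infty(\R \times \overline{\Omega})$, test the equation of $u_k$ against $\phi u_k$, and the equation of $w$ against $\phi w$. Comparing the results, one finds $\tr_g \hat{\tau} = \hat{\nu}$. It follows that $\mathcal{L}(u_k) \dd x \dd t \rightharpoonup \mathcal{L}(w) \dd x \dd t + \frac{1}{q} \hat{\nu}$. Identity (\ref{eq_stress}) with $X = \phi \partial_t$ then gives $\partial_t \hat{\nu} = 0$ in the limit. Hence $\hat{\nu} = \mathrm{d}t \otimes \nu$ for a finite measure $\nu$ on $\overline{\Omega}$. By (\ref{eq_energy}), the energies converge locally uniformly to $E_\infty$, so
\[E_\infty = J(w) + \frac{1}{q} \nu(\overline{\Omega}).\]

Now we work in one of the charts of Section 1.3. We keep the same letters for the reflected functions and measures, and we call $\mu_\infty$ the weak limit of $e(u_k) \dd z$. One has
\begin{equation}\label{eq_comparable}
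\mu_\infty \leq C \left( e(w) \dd z + \hat{\nu} \right).
\end{equation}
For every $h$, the sequence $\min(\vert u_k \vert, h)^{p+1}$ converges in $L^1$ to a function which is at most $\vert w \vert^{p+1}$. Apply Proposition \ref{prop_key} with $H = 0$ to the rescaled functions (\ref{eq_scaling}), and let $k \rightarrow \infty$. We find that for every $\epsilon > 0$, there exists $A > 0$ such that, whenever $B(z, 3r) \subset B_2$,
\begin{equation}\label{eq_defect}
r^{q-n} \mu_\infty(B(z, 3r)) < A \quad \Longrightarrow \quad \hat{\nu}(B(z, r)) \leq \epsilon \mu_\infty(B(z, 3r)).
\end{equation}

If $q \notin \N$, then $A$ is arbitrary, and letting $\epsilon \rightarrow 0$ gives $\nu = 0$. Then $\hat{\tau} = 0$ as well, so $u_k \rightarrow w$ strongly in $H^1_\mathrm{loc} \cap L^{p+1}_\mathrm{loc}$. We can pass to the limit in (\ref{eq_stress}), which shows that $w \in \mathscr{S}$. This proves Proposition \ref{prop_sequence} in that case.

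\subsection{The case $q \in \N$}

Set $m = N - q \geq 1$. We use the following result, which is contained in Proposition 3.1 of \cite{ADHR}.

\begin{thm}[Arroyo-Rabasa, De Philippis, Hirsch and Rindler]\label{thm_ADHR}
Let $S$ be a matrix-valued measure on an open subset of $\R^N$, whose divergence is a measure. Assume that $\frac{\mathrm{d}S}{\mathrm{d}\vert S \vert}$ has rank at least $m$, $\vert S \vert$-almost everywhere. Then the restriction of $\vert S \vert$ to the set where $\limsup_{r \rightarrow 0} r^{-m} \vert S \vert(B(x, r)) > 0$ has a density with respect to $\mathcal{H}^m \llcorner \Sigma$, for some countably $m$-rectifiable set $\Sigma$.
\end{thm}

\paragraph{Step 1: the defect has a positive density.} We stay in the chart. For $\hat{\nu}$-almost every $z$, the ratio $\mu_\infty(B(z, r)) / \hat{\nu}(B(z, r))$ has a finite limit as $r \rightarrow 0$, by the differentiation theorem. One also has $\limsup \hat{\nu}(B(z, r)) / \hat{\nu}(B(z, 3r)) > 0$ almost everywhere. Indeed, where this fails, $\hat{\nu}(B(z, r)) = o(r^n)$, and such points form a $\hat{\nu}$-null set. At a point with these two properties, $r^{q-n} \mu_\infty(B(z, r))$ cannot tend to zero, since (\ref{eq_defect}) would then give $\hat{\nu}(B(z, r)) = o\left( \mu_\infty(B(z, 3r)) \right)$. By (\ref{eq_comparable}), we conclude that
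\[\limsup_{r \rightarrow 0} r^{-m} \left( e(w) \dd x + \nu \right)(B(x, r)) > 0 \quad \text{ for } \nu\text{-almost every } x.\]
As $m < N$, the set of such $x$ has Lebesgue measure zero. So $\nu$ is singular, and the differentiation theorem allows us to drop $e(w) \dd x$. Thus $\limsup r^{-m} \nu(B(x, r)) > 0$ for $\nu$-almost every $x$.

\paragraph{Step 2: rectifiability.} Take $\chi \in \mathscr{C}_\mathrm{c}^\infty(\R)$, nonnegative, of integral $1$, with a small support. Multiply the spatial block of the tensor $T$ of $u_k$ by $\chi(t)$, integrate in time, and let $k \rightarrow \infty$. The limit is a measure
\[S = S_w \dd x + \left( \mathsf{A}(x) - \frac{1}{q} \mathrm{Id} \right) \nu,\]
where $S_w$ is integrable, and $\mathsf{A}(x)$ is $g$-symmetric, nonnegative, and of trace $1$. By (\ref{eq_local}) and since $\partial_t u_k \rightarrow 0$, the divergence of $S$ is a measure. As in Lemma \ref{lem_record}, the kernel of $\mathsf{A} - \frac{1}{q} \mathrm{Id}$ has dimension at most $q$, so its rank is at least $m$. For almost every constant $c$, the matrix $S_w + c \, \mathrm{Id}$ is invertible almost everywhere. Theorem \ref{thm_ADHR} applied to $S + c \, \mathrm{Id} \dd x$, together with Step 1, gives $\nu = \vartheta \, \mathcal{H}^m \llcorner \Sigma$ with $\Sigma$ countably $m$-rectifiable.

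\paragraph{Step 3: the balance law.} At $\nu$-almost every $x$, the measures $r^{-m} S(x + r \, \cdot)$ converge weakly to $\vartheta(x) \left( \mathsf{A}(x) - \frac{1}{q} \mathrm{Id} \right) \mathcal{H}^m \llcorner T_x \Sigma$, and $\vert \diver S \vert(B(x, r)) = O(r^m)$. The limit is therefore divergence-free, which forces the range of $\mathsf{A}(x) - \frac{1}{q} \mathrm{Id}$ to lie in $T_x \Sigma$. Its rank is then exactly $m$. The eigenvalue $\frac{1}{q}$ of $\mathsf{A}(x)$ has multiplicity $q$ and exhausts the trace, so $\mathsf{A}(x) - \frac{1}{q} \mathrm{Id}$ is $- \frac{1}{q}$ times the orthogonal projection on $T_x \Sigma$. Passing to the limit in (\ref{eq_stress}) with $X = \chi(t) Y(x)$, and using a partition of unity, one obtains (\ref{eq_balance}). If $w$ is bounded, then $w \in \mathscr{S}$, and the right-hand side of (\ref{eq_balance}) is zero. This ends the proof of Proposition \ref{prop_sequence}. \qed

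\section{Uniqueness of the limit and stabilisation}

\subsection{A \L{}ojasiewicz inequality along solutions}

The functional $J$ is not bounded below on any ball of $H_0^1(\Omega)$, so the usual \L{}ojasiewicz-Simon inequality in the energy space makes no sense here. Corollary \ref{cor_key} provides a version which holds along solutions, for every $q$.

\begin{prop}\label{prop_loja}
Let $w \in \mathscr{S}$ be bounded. Assume that $p$ is an odd integer, or that $\mathcal{A} = - \Delta + \beta - f^\prime(w)$ is injective on $H_0^1(\Omega)$. There exist $\delta, C > 0$ and $\theta \in \left( 0, \frac{1}{2} \right]$, with $\theta = \frac{1}{2}$ in the second case, such that every solution on $[t, t+6]$ with $\cN(u - w; t, t+6) \leq \delta$ satisfies
\[\vert E(t) - J(w) \vert^{1 - \theta} \leq C \left( \int_t^{t+6} \Vert \partial_t u \Vert_{L^2}^2 \right)^{\frac{1}{2}}.\]
\end{prop}

\begin{proof}
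We may assume that $t = -3$. Write $\mathsf{D} = \int_{-3}^3 \Vert \partial_t u \Vert_{L^2}^2 \leq \delta$.

\paragraph{Step 1: finite-dimensional reduction.} Fix $r > N$, and set $\mathcal{Y} = W^{2,r} \cap H_0^1 \subset \mathscr{C}^1(\overline{\Omega})$. By elliptic regularity, $\mathcal{Y}$ contains $w$ and the finite-dimensional kernel $\mathcal{K}$ of $\mathcal{A}$, and $\mathcal{A}$ is an isomorphism from $\mathcal{Y} \cap \mathcal{K}^\perp$ to $L^r \cap \mathcal{K}^\perp$. Let $\Pi$ be the $L^2$-orthogonal projection on $\mathcal{K}$. If $p$ is an odd integer, the analytic implicit function theorem gives an analytic map $\xi \mapsto w_\xi \in \mathcal{Y}$, defined for small $\xi \in \mathcal{K}$, such that $w_0 = w$,
\[\Pi (w_\xi - w) = \xi \quad \text{ and } \quad \Phi_\xi := - \Delta w_\xi + \beta w_\xi - f(w_\xi) \in \mathcal{K}.\]
The gradient of the analytic function $\xi \mapsto J(w_\xi)$ is $\Phi_\xi$. By \L{}ojasiewicz's inequality in finite dimension (see \cite{Simon}), there exists $\theta \in \left( 0, \frac{1}{2} \right]$ such that
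\begin{equation}\label{eq_loja}
\vert J(w_\xi) - J(w) \vert^{1 - \theta} \leq C \Vert \Phi_\xi \Vert_{L^2} \quad \text{ for small } \xi.
\end{equation}
If $\mathcal{K} = \{ 0 \}$, all this is trivially true with $\xi = 0$ and $\theta = \frac{1}{2}$.

We choose $\xi = \Pi (u(0) - w)$, and we set $v = u - w_\xi$, $\mathcal{E} = E(-3) - J(w_\xi)$,
\[\cN_0 = \cN(v; -2, 2) \quad \text{ and } \quad \mathcal{R} = \mathsf{D} + \Vert \Phi_\xi \Vert_{L^2}^2 + \sup_{\vert t \vert \leq 3} \Vert v(t) \Vert_{L^2}^2.\]
Both $\xi$ and $\cN_0$ tend to zero with $\delta$, and
\begin{equation}\label{eq_v}
\square v + \gamma \partial_t v + \beta v + \Phi_\xi = f(w_\xi + v) - f(w_\xi).
\end{equation}

\paragraph{Step 2: we prove that $\cN_0 + \vert \mathcal{E} \vert \leq C \mathcal{R}$.} Write $a(t) = \Vert v(t) \Vert_{H_0^1}^2$, $b(t) = \Vert v(t) \Vert_{L^{p+1}}^{p+1}$, and $F(y) = \frac{1}{p+1} \vert y \vert^{p+1}$. As $w_\xi$ is bounded, for every $\eta > 0$, one has
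\[\left\vert F(w_\xi + v) - F(w_\xi) - f(w_\xi) v - F(v) \right\vert + \left\vert \left( f(w_\xi + v) - f(w_\xi) \right) v - \vert v \vert^{p+1} \right\vert \leq \eta \vert v \vert^{p+1} + C_\eta v^2.\]
Let $\chi \in \mathscr{C}_\mathrm{c}^\infty((-3, 3))$ be nonzero. Expand the energy around $w_\xi$, using $\vert E(t) - E(-3) \vert \leq C \mathsf{D}$, and test (\ref{eq_v}) against $\chi^2 v$. This gives
\[\left\vert \int \chi^2 \left( \frac{a}{2} - \frac{b}{p+1} - \mathcal{E} \right) \right\vert + \left\vert \int \chi^2 (a - b) \right\vert \leq \eta \int \chi^2 b + C_{\eta, \chi} \mathcal{R}.\]
For $\eta$ small, we deduce
\[\int \chi^2 (a + b) \leq C_\chi \left( \vert \mathcal{E} \vert + \mathcal{R} \right) \quad \text{ and } \quad \vert \mathcal{E} \vert \leq C_\chi \left( \int \chi^2 b + \mathcal{R} \right).\]
Use the first inequality with $\chi = 1$ on $[-2, 2]$, and the second one with $\chi$ supported in $(-1, 1)$. One finds
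\begin{equation}\label{eq_step2}
\cN_0 + \vert \mathcal{E} \vert \leq C \int_{-1}^1 b + C \mathcal{R}.
\end{equation}
Since $w_\xi$ is bounded in $\mathscr{C}^1$, we can fix $H$ such that $e(u) \leq C e(v)$ wherever $e(u) > H$. Given $\epsilon > 0$, Corollary \ref{cor_key} applies if $\delta$ is small enough, and we may take $h \geq \Vert w_\xi \Vert_{L^\infty}$. One has $\vert v \vert \leq 2 \vert u \vert$ where $\vert u \vert > h$, and $\vert v \vert^{p+1} \leq (2h)^{p-1} v^2$ elsewhere. Therefore
\[\int_{-1}^1 b \leq C \epsilon \cN_0 + C_\epsilon \mathcal{R}.\]
We fix $\epsilon$ small, and we absorb the first term in (\ref{eq_step2}).

\paragraph{Step 3: we prove that $\mathcal{R} \leq C \mathsf{D}$.} Below, $o(1)$ is a quantity which tends to zero with $\delta$. Set $\mathcal{Q} = f(w_\xi + v) - f(w_\xi) - f^\prime(w) v$. For every $\eta > 0$, one has $\vert \mathcal{Q} \vert \leq \eta \vert v \vert + C_\eta \vert v \vert^p$ if $\xi$ is small enough. As $\frac{p}{p+1} > \frac{1}{2}$, this gives $\Vert \mathcal{Q} \Vert_{L^1((-1, 1) \times \Omega)} = o(1) \cN_0^{1/2}$.

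Let $\overline{v} = \int \chi(t) v(t) \dd t$, where $\chi \in \mathscr{C}_\mathrm{c}^\infty((-1, 1))$ has integral $1$. By (\ref{eq_v}),
\[\mathcal{A} \overline{v} + \Phi_\xi = \psi, \quad \text{ with } \quad \Vert \psi \Vert_{L^1} \leq C \mathsf{D}^{1/2} + o(1) \cN_0^{1/2}.\]
Testing against $\mathcal{K}$, one finds $\Vert \Phi_\xi \Vert_{L^2} \lesssim \Vert \psi \Vert_{L^1}$. Testing against $\mathcal{Y} \cap \mathcal{K}^\perp \subset L^\infty$, one finds by duality that $\Vert \overline{v} - \Pi \overline{v} \Vert_{L^1} \lesssim \Vert \psi \Vert_{L^1}$. Moreover, $\Pi v(0) = 0$, and $\Vert v(t) - \overline{v} \Vert_{L^2} \lesssim \mathsf{D}^{1/2}$ for $\vert t \vert \leq 3$. Hence $\Vert \overline{v} \Vert_{L^1} \leq C \mathsf{D}^{1/2} + o(1) \cN_0^{1/2}$. Finally, $\Vert \overline{v} \Vert_{L^2} \leq \eta \Vert \overline{v} \Vert_{H_0^1} + C_\eta \Vert \overline{v} \Vert_{L^1}$, and $\Vert \overline{v} \Vert_{H_0^1} \lesssim \cN_0^{1/2}$. Altogether, for every $\eta > 0$, one has $\mathcal{R} \leq C_\eta \mathsf{D} + \eta \cN_0$ if $\delta$ is small enough. The claim follows from Step 2.

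We have shown that $\vert \mathcal{E} \vert + \Vert \Phi_\xi \Vert_{L^2}^2 \leq C \mathsf{D}$. With (\ref{eq_loja}), this gives $\vert E(-3) - J(w) \vert \leq C \mathsf{D} + C \mathsf{D}^{\frac{1}{2(1 - \theta)}}$, which is the result since $\mathsf{D} \leq 1$ and $\theta \leq \frac{1}{2}$.
\end{proof}

\subsection{Uniqueness of the limit}

Here, we prove the second part of Theorem \ref{thm_convergence}. By the first part, it suffices to show that $u(t)$ converges in $L^2(\Omega)$. The trajectory is continuous and precompact in $L^2(\Omega)$, so its set of limit points is connected. A countable connected metric space has only one point, which settles case \emph{(a)}.

In cases \emph{(b)} and \emph{(c)}, let $w$ be the limit in question, and set $\mathsf{H}(t) = E(t) - J(w)$, which decreases to zero. Let $\delta$ and $\theta$ be given by Proposition \ref{prop_loja}. By the first part of the theorem, there exist $\delta^\prime, t_\ast > 0$ such that $\cN(u - w; t, t+6) \leq \delta$ whenever $t \geq t_\ast$ and $\Vert u(t) - w \Vert_{L^2} \leq \delta^\prime$. For such $t$, the quantity $\mathsf{D} = \int_t^{t+6} \Vert \partial_t u \Vert_{L^2}^2$ satisfies
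\[\mathsf{H}(t)^{1 - \theta} \leq C \mathsf{D}^{1/2} \quad \text{ and } \quad \alpha \mathsf{D} \leq \mathsf{H}(t) - \mathsf{H}(t+6).\]
By concavity of $y \mapsto y^\theta$, this gives
\[\sup_{0 \leq t^\prime \leq 6} \Vert u(t + t^\prime) - u(t) \Vert_{L^2} \leq \sqrt{6 \mathsf{D}} \leq C_2 \left( \mathsf{H}(t)^\theta - \mathsf{H}(t+6)^\theta \right).\]
Since $w$ is a limit point, there are times $t_0 \geq t_\ast$ for which $\eta = \Vert u(t_0) - w \Vert_{L^2} + C_2 \mathsf{H}(t_0)^\theta$ is arbitrarily small. If $\eta \leq \delta^\prime$, the previous inequality applies by induction at all the times $t_0 + 6j$, and it gives $\Vert u(t) - w \Vert_{L^2} \leq \eta$ for all $t \geq t_0$. Hence $u(t) \rightarrow w$ in $L^2(\Omega)$. \qed

\subsection{Stabilisation below the threshold}

Here, we prove Theorem \ref{thm_stabilisation}.

\paragraph{Step 1: small energies.} The operator $- \Delta + \beta$ is injective, so Proposition \ref{prop_loja} applies to $w = 0$, with $\theta = \frac{1}{2}$. By Lemma \ref{lem_averaged}, there exists $E_\ast > 0$ such that every global solution with $E(t_0) \leq E_\ast$ satisfies $\cN(u; t, t+6) \leq \delta$ for $t \geq t_0 + 1$. For such $t$, one obtains
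\[E(t) \leq C \int_t^{t+6} \Vert \partial_t u \Vert_{L^2}^2 \leq \frac{C}{\alpha} \left( E(t) - E(t+6) \right).\]
Thus $E(t) \leq C e^{- \lambda (t - t_0)} E(t_0)$ for $t \geq t_0$, and Lemma \ref{lem_averaged} gives the same bound for $\cN(u; t+1, t+2)$. This proves the decay for $E_0 \leq E_\ast$. Applied to a stationary solution, it shows that $d \geq E_\ast > 0$.

\paragraph{Step 2: energies below $d$.} Let $q \notin \N$ and $E_0 < d$. By Step 1, it suffices to find $T > 0$ such that $E(T) \leq E_\ast$ for every global solution with $E(0) \leq E_0$. If there is no such $T$, then there are global solutions $u_k$ with $E_k(0) \leq E_0$ and $E_k(2k^2) > E_\ast$. Split $[0, 2k^2]$ into $k$ intervals of length $2k$. On one of them, with centre $T_k \geq k$, the energy decreases by at most $E_0 / k$. By (\ref{eq_energy}), Proposition \ref{prop_sequence} applies to a subsequence, and it provides $w \in \mathscr{S}$ with $0 < E_\ast \leq J(w) \leq E_0 < d$. This contradicts the definition of $d$. \qed

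\end{document}
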